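\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bk}{\mathbf k}
\newcommand{\sP}{\mathsf P}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Conf}{\mathrm{Conf}}

\begin{document}

\title{The twistor equation on closed Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study twistor spinors on closed Lorentzian manifolds of any dimension, with no assumption on their singularities. Such a manifold is conformally flat or belongs to one of six classes. Four classes are modelled on known local geometries. The other two contain all cases in which the Dirac current changes its causal type. They are built from asymptotically conical Ricci-flat manifolds and from Cheng--Yau metrics. In dimension five the first of these consists of quotients of doubled gravitational instantons.
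\end{abstract}

\section{Introduction}

Twistor spinors are the spinorial counterpart of conformal Killing fields. They solve a conformally invariant overdetermined equation which goes back to R.~Penrose. On closed Riemannian manifolds they are well understood. By the work of A.~Lichnerowicz, a conformal change turns them into parallel spinors or sums of Killing spinors, and zeros occur only on the round sphere (cf.\ \cite{Li}, \cite{BFGK}). W.~K\"uhnel and H.-B.~Rademacher related zeros on more general spaces to asymptotically locally Euclidean (ALE) metrics (\cite{KR}).

In Lorentzian signature a twistor spinor induces a causal conformal Killing field, its Dirac current. The spinor is called singular where this field vanishes or changes its causal type. H.~Baum and F.~Leitner (\cite{BL}) asked which Lorentzian geometries carry twistor spinors. Extending work of J.~Lewandowski (\cite{Lew}), they gave the local answer for non-singular spinors in dimension $n\le 7$. We consider the global form of their question:
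\begin{enumerate}
\item {\em Which closed Lorentzian manifolds carry twistor spinors?}
\item {\em Can the Dirac current change its causal type on a closed manifold that is not conformally flat, and what does this imply for the geometry?}
\end{enumerate}

The closest earlier results are local. Leitner (\cite{Le07}) determined the local geometries in all dimensions away from a singular set, and he described the possible zero sets (\cite{Le09}). C.~Frances (\cite{Fr}) proved that a zero forces conformal flatness if the metric is analytic. Leitner (\cite{Le07b}) also extended the product of a line with the Eguchi--Hanson space across a light cone by a flat metric. This gives a singular twistor spinor on a non-compact manifold with a $C^1$-metric. A general framework for the singular sets is the curved orbit decomposition of \cite{CGH}.

We show that a closed Lorentzian manifold with a twistor spinor is conformally flat or belongs to one of six classes (cf.\ Theorem \ref{main}). The Dirac current can change its type, and this happens in exactly two ways. In the first, two static spacetimes over asymptotically conical Ricci-flat manifolds are joined along null infinity. Every simply connected ALE space with a parallel spinor occurs here. For instance, each of the manifolds $\Sp^1\times\#_p(\Sp^2\times \Sp^2)$, $p\ge1$, carries analytic examples that are not conformally flat. In the second way, the manifold is a suspension of a Ricci-flat K\"ahler cone, the basic examples coming from Cheng--Yau metrics whose potential is smooth up to the boundary. As far as we know, neither family of closed Lorentzian manifolds has been described before.

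One of the six classes, the locally conformally Brinkmann manifolds, involves free functions and need not contain a global Brinkmann metric. For this class we add nothing to the known local description, and we do not exclude zeros. In all other cases the spinor has no zeros and its Dirac current is Killing for a global metric in the conformal class.

Section 2 recalls the tractor form of the twistor equation. In section 3 we introduce the six classes and construct the new examples. Section 4 treats Dirac currents which are somewhere timelike or twisting. In section 5 we prove the classification and make it explicit for $n\le5$ (cf.\ Corollary \ref{low}).

\section{The twistor equation and tractors}

Throughout, $(M^n,g)$ is a smooth, connected, oriented and time-oriented Lorentzian manifold with $n\ge3$. In a signature, the timelike directions are counted first. If $M$ is spin, a {\em twistor spinor} is a non-trivial solution $\varphi$ of
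\[
\nabla_v\varphi+\tfrac1n\,v\cdot D\varphi=0\qquad\mbox{for all }v\in TM .
\]
The {\em Dirac current} of a spinor is defined by $g(V_\varphi,v)=-\langle v\cdot\varphi,\varphi\rangle$. It is causal and future-directed, and it has the same zeros as $\varphi$ (\cite[Proposition 3.1]{BL}).

The conformal class determines the tractor bundle $\cT$ (cf.\ \cite{BEG}). It has a metric of signature $(2,n)$, a distinguished null line bundle and a metric connection $\nabla$, which is flat if and only if $M$ is conformally flat. Metrics in the conformal class correspond to positive sections $X$ of the null line bundle, where $e^{2\omega}g$ corresponds to $e^\omega X$. Each metric splits $\cT=\RR Y\oplus TM\oplus\RR X$, with $Y$ null, $\langle X,Y\rangle=1$ and $TM=\{X,Y\}^\perp$. If $\sP$ is the Schouten tensor, so that $\Ric=(n-2)\sP+\mathrm{tr}\,\sP\cdot\mathrm{id}$, then
\begin{equation}\label{conn}
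\nabla_vX=v,\qquad \nabla_vY=\sP v,\qquad
\nabla_vw=\nabla^g_vw-g(v,w)Y-g(\sP v,w)X .
\end{equation}
We use the following known facts.

\begin{prop}\label{facts}
\begin{enumerate}
\item {\em(cf.\ \cite[2.1]{CG10})} Let $\cA$ be a parallel skew endomorphism of $\cT$ and write $\cA X=V+\lambda X$ with $V\in TM$. Then $V$ is a conformal Killing field, it determines $\cA$, and $\lambda=-\frac1n\mathrm{div}\,V$. The field $V$ inserts trivially into every argument of the Weyl tensor $W$ and of the Cotton tensor. Its flow acts on $\cT$ with Lie derivative $\nabla_V-\cA$.
\item {\em(cf.\ \cite[sections 3, 4]{Le09})} Twistor spinors correspond to parallel sections of the spinor bundle of $\cT$. The Dirac current $V_\varphi$ is the vector field of a parallel skew endomorphism $\cA_\varphi$, which arises from this section by a $Spin_o(2,n)$-equivariant quadratic map.
\item {\em(cf.\ \cite{CG03})} Let $\bk$ be a Ricci-flat metric of signature $(2,n)$ with a free and proper $\RR_+$-action whose generator $\zeta$ satisfies $\nabla\zeta=\mathrm{id}$. Then $\{\bk(\zeta,\zeta)=0\}/\RR_+$ is a conformal Lorentzian manifold, and its tractor connection is induced by the Levi-Civita connection of $\bk$.
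\item {\em(cf.\ \cite{Ko})} The conformal group $\Conf(M)$ is a Lie group. It acts freely and properly on the Cartan bundle $\cG$ of frames of $\cT$ adapted to $\RR X$.
\end{enumerate}
\end{prop}

If the field $V$ of $\cA$ is Killing for $g$, then (\ref{conn}) gives
\begin{equation}\label{kill}
\cA X=V,\qquad \cA v=\nabla^g_vV-g(v,V)Y-g(\sP v,V)X .
\end{equation}
Every Dirac current is causal, and $Spin_o(2,n)$ acts transitively on the non-zero null vectors. Hence, writing $|x|^2=\langle x,x\rangle$,
\begin{equation}\label{cone}
|\cA_\varphi x|^2\le0\qquad\mbox{for all null }x\in\cT .
\end{equation}
Two remarks will produce examples. A subgroup of $Spin_o(2,n)$ which fixes a non-zero spinor does not contain $-1$. So if the holonomy group of $\cT$ lies in the image of such a subgroup, then $M$ has a spin structure with a twistor spinor. Moreover, for an analytic connection over a simply connected manifold the holonomy group is determined by any open subset. In particular, local parallel sections extend.

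\section{Twistor spinors on closed Lorentzian manifolds -- Examples}

We now define the classes that occur in Theorem \ref{main}. They are not disjoint. In each of them we give closed examples with twistor spinors which are not conformally flat.

\subsection{Brinkmann, Fefferman and product geometries}

{\bf Class (B).} {\em $M$ carries a twistor spinor whose Dirac current is lightlike and non-twisting wherever it is non-zero.} Away from the zeros, $M$ is then locally conformal to a Brinkmann space with a parallel spinor (\cite[Proposition 4.3]{BL}).

\begin{example}
Let $n\ge4$ and let $H$ be a function on $(\RR\times\RR^{n-2})\setminus\{0\}$ with $H(4u,2x)=\frac14H(u,x)$. The pp-metric $2\,du\,dv+H\,du^2+|dx|^2$ has parallel spinors with Dirac current $\partial_v$. As twistor spinors, they are invariant under $v\mapsto v+1$ and under the homothety $(u,v,x)\mapsto(4u,v,2x)$. The quotient $\Sp^1\times\Sp^{n-2}\times\Sp^1$ is of class (B), and for generic $H$ it is not conformally flat. The foliation $\partial_v^\perp$ has holonomy along $u=0$, so no global metric in the conformal class makes $\partial_v$ parallel.
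\end{example}

\noindent{\bf Class (F).} {\em $M$ has a nowhere vanishing lightlike conformal Killing field $V$ whose flow is relatively compact in $\Conf(M)$. Near every point $M$ is conformal to a Fefferman space, with $V$ tangent to the fibres.} The Fefferman spaces of closed non-spherical strictly pseudoconvex spin manifolds are examples (\cite{Ba}).

\medskip\noindent{\bf Class (R).} {\em A finite covering of $M$ is conformal to the product of a flat Lorentzian torus and a closed simply connected Riemannian manifold with a parallel spinor.} An example is $\Sp^1\times K3$.

\medskip\noindent{\bf Class (S).} {\em The universal covering of $M$ is conformal to a metric product $S\times K$. Here $S$ is a Lorentzian Einstein--Sasaki manifold of dimension $2m+1$ with $\Ric=-2m\,g_S$ and Reeb field $V$, and the Riemannian metric $g_S+2V^\flat\otimes V^\flat$ is complete. The factor $K$ is a complete Riemannian manifold of dimension $k-1$ whose cone has a parallel spinor.} We allow $S$ to be a timelike line, and $K$ to be a point or a line. For an example, let $S$ be the unit circle bundle in the canonical bundle of a closed negative K\"ahler--Einstein manifold which is not a ball quotient, and let $K$ be a point or a unit sphere. The proof of Proposition \ref{CY} below, with empty boundary, gives twistor spinors on it.

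\subsection{Twistor spinors on doubles of ALE spaces}

A {\em Ricci-flat pair} $(Q,h,\rho)$ consists of the following data. The closed connected manifold $Q$ of dimension $n-1$ is cut by a connected hypersurface $L$ into two halves $N_\pm$. The function $\rho$ is a defining function of $L$ on a collar, with $\pm\rho>0$ on $N_\pm$. Finally, $h$ is a Ricci-flat Riemannian metric on $N_+\cup N_-$, and on the collar
\begin{equation}\label{sc}
h=\frac{d\rho^2}{\rho^4}+\frac{\gamma}{\rho^2}\,,
\end{equation}
where $\gamma$ is a symmetric tensor that is smooth across $L$ and positive definite on $TL$. Thus both halves are complete and asymptotic to the cone over $L$. They are scattering metrics in the sense of \cite{Me}, and their expansions in $\rho$ continue each other.

On $\RR\times(Q\setminus L)$ consider the metric $-dt^2+h$. With $u=t+1/\rho$ we have
\begin{equation}\label{scri}
\rho^2(-dt^2+h)=-\rho^2du^2-2\,du\,d\rho+\gamma ,
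\end{equation}
which is smooth and Lorentzian across $\rho=0$. Using $u$ as the time coordinate over the collar, we obtain a conformal Lorentzian manifold $\cM(Q)\cong\RR\times Q$. The field $V=\partial_t=\partial_u$ is lightlike on the hypersurface $\cI$ over $L$ and timelike elsewhere.

\medskip\noindent{\bf Class (A).} {\em $M$ is the quotient of $\cM(Q)$ by a map $(t,q)\mapsto(t+\ell,\phi(q))$. Here $\ell>0$, $Q$ is a Ricci-flat pair whose halves carry parallel spinors, and $\phi$ is an automorphism of $(Q,h,\rho)$.}

\medskip
A complete manifold $(N^d,h)$, $d\ge3$, is {\em ALE} if outside a compact set it is $(\RR^d\setminus\mbox{ball})/\Gamma$, with $\Gamma\subset O(d)$ finite and $\partial^j(h-\delta)=O(|x|^{-\tau-j})$ for some $\tau>0$ and all $j$. For $d=4$ the next lemma is essentially due to Kronheimer (\cite{Kr}). For even $d\ge6$ the smoothness of the Kelvin transform used below was proved by Y.~Chen (\cite[Corollary 1.3]{Ch}). We need analyticity and give a direct argument.

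\begin{lemma}\label{ale}
Let $(N^d,h)$ be ALE with a parallel spinor. Then its end is the quotient by $\Gamma$ of a punctured ball $0<|y|<\varepsilon$, on which $h=\Theta^{-2}\hat h$. The metric $\hat h$ and the function $\Theta$ are $\Gamma$-invariant and analytic on the whole ball, the coordinates $y$ are normal for $\hat h$, and $\Theta=|y|^2+O(|y|^4)$.
\end{lemma}

\begin{proof}
If $\Gamma$ is trivial, $N$ is Euclidean by Bishop--Gromov. Otherwise $d$ is even, since $\Gamma\subset SO(d)$ acts freely on the sphere. As $h$ is Ricci-flat, the coordinates at infinity can be chosen harmonic and $\Gamma$-equivariant, with $\tau=d-2$ (\cite{Bar}, \cite{BKN}).

We first extend the conformal class analytically over infinity. For $d=4$ the metric is anti-self-dual. An anti-self-dual ALE metric of order greater than $3/2$ has an analytic conformal orbifold compactification (\cite[Proposition 12]{CLW}). Now let $d\ge6$. The matrix $q=h-\delta$ satisfies
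\[
\Delta q=a(q)(q,\partial^2q)+b(q)(\partial q,\partial q),
\]
where $a(q)$ and $b(q)$ are bilinear maps depending analytically on $q$. Put $y=x/|x|^2$ and $q=|y|^{d-2}w(y)$. Then $\partial_{x^i}q=|y|^{d-2}D_iw$, where
\[
D_i=\sum_j(|y|^2\delta_{ij}-2y_iy_j)\,\partial_{y^j}-(d-2)\,y_i .
\]
Since $\Delta_xq=|y|^{d+2}\Delta_yw$, we get
\[
\Delta_yw=|y|^{d-6}\Big(a(|y|^{d-2}w)(w,D^2w)+b(|y|^{d-2}w)(Dw,Dw)\Big).
\]
We have $\partial^jw=O(|y|^{-j})$, so the right side is Lipschitz. As $w$ is bounded, it extends over $0$ as a $C^{2,\alpha}$-solution. The system is elliptic near $0$, and it is analytic because $d$ is even. Hence $w$ is analytic (\cite{Mo}). So is
\[
\hat h=|y|^4h=|dy|^2+|y|^{d-6}\sum w_{ij}\,\xi^i\xi^j,\qquad \xi^i=|y|^2dy^i-2y^i\langle y,dy\rangle .
\]

In either case $h=\Theta^{-2}\hat h$ on the punctured ball, with $\hat h$ analytic and invariant. The formulas (\ref{conn}) hold in any signature. They show that the tractor $Y$ of the Ricci-flat metric $h$ is parallel, so it extends analytically over $0$. With respect to $\hat h$ it has the form $\Theta Y+\mathrm{grad}\,\Theta+\mu X$, where
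\[
\mathrm{Hess}\,\Theta+\Theta\,\sP+\mu\,\hat h=0,\qquad \mathrm{grad}\,\mu=\sP(\mathrm{grad}\,\Theta).
\]
Completeness of $h$ gives $\Theta(0)=0$. The tractor is null and non-zero, so $d\Theta(0)=0$ and $\mu(0)\ne0$. The two equations now show that at $0$ the Hessian of $\Theta$ is a non-zero multiple of $\hat h$ and the third covariant derivative vanishes. It remains to rescale $\hat h$ by a constant and to pass to normal coordinates.
\end{proof}

Write $y=\rho\,\theta$ with $\theta\in\Sp^{d-1}$, and let $\rho$ take both signs. Then $\hat h=d\rho^2+\rho^2\gamma_\rho$ and $\Theta=\rho^2(1+\rho^2b)$, with $\gamma_\rho$ and $b$ analytic in $(\rho,\theta)$. Hence $h$ has the form (\ref{sc}) on $(-\varepsilon,\varepsilon)\times\Sp^{d-1}/\Gamma$. Each side of this collar is a copy of the end of $N$. Attaching a copy of $N$ to each side gives an analytic Ricci-flat pair $Q_N$, the {\em double} of $N$.

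\begin{prop}\label{double}
Let $N$ be a simply connected, non-flat ALE manifold with a parallel spinor, and let $\ell>0$. Then $\cM(Q_N)/\ell\ZZ\cong\Sp^1\times Q_N$ is a closed analytic spin manifold which is not conformally flat. It carries a twistor spinor with Dirac current $V$.
\end{prop}

\begin{proof}
The half $\RR\times N$ is Ricci-flat and not flat, so $W\neq0$ somewhere. Clifford multiplication by $\partial_t$ preserves its parallel spinors. A normalized eigenspinor is invariant under time translations and has Dirac current $\partial_t$. The manifold $\cM(Q_N)$ is analytic and simply connected. By the remarks at the end of section 2, it is spin and the spinor extends to a twistor spinor. The extension is again invariant, so it descends.
\end{proof}

The spaces of Kronheimer (\cite{Kr}) and Joyce (\cite{Jo}) thus give examples in every odd dimension $n\ge5$. The link $L$ need not be a space form. The $G_2$-metric of Bryant and Salamon on $\Lambda^2_-\Sp^4$ (\cite{BS}) has the form (\ref{sc}) with $\gamma$ even and analytic in $\rho$, and the same proof gives an example with $n=8$.

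For ALE halves, doubling is the only possibility.

\begin{prop}\label{rigid}
Let $Q$ be a Ricci-flat pair whose halves are simply connected ALE manifolds with parallel spinors. Then $N_-$ is isometric to $N_+$, and there is a conformal diffeomorphism $\cM(Q)\to\cM(Q_{N_+})$ which preserves $V$.
\end{prop}

\begin{proof}
Put $M=\cM(Q)$ and $M_\pm=\cM(Q_{N_\pm})$. Let $\iota_\pm$ identify $\RR\times N_\pm\subset M$ with the half $\pm\rho>0$ of $M_\pm$. These maps lift to the Cartan bundles and preserve the Cartan connections $\omega$. Fix a frame $\hat p$ over a point $p\in\cI$.

We first extend $\iota_+$ to $\hat p$. Choose an $\omega$-constant vector field $\xi$ whose integral curve $c$ through $\hat p$ projects to a null geodesic that crosses $\cI$ transversally into $\RR\times N_+$. There the geodesic has the form $(t_0-s,x(s))$, where $x(s)$ is a unit speed geodesic of $N_+$ going to infinity as $s\to\infty$. Use the coordinates $x=y/|y|^2$ from Lemma \ref{ale}. Then $h-\delta=O(|x|^{-2})$ and $\ddot x=O(|x|^{-3})$. So $|x|^2$ is eventually uniformly convex in $s$. It follows that $\dot x=\theta+O(s^{-2})$ and $x=s\theta+O(1)$ for a unit vector $\theta$.

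The coordinates $u=t+|x|$, $\rho=1/|x|$ and $x/|x|$ of $M_+$ therefore have derivatives $O(s^{-2})$. Hence in $M_+$ the geodesic has finite coordinate length and converges to a point with $\rho=0$. Lift it by a local section of the Cartan bundle. The curve $\iota_+c$ differs from this lift by a curve in the structure group. Both have convergent developments in $O(2,n)$, so that curve converges. Thus $\iota_+c$ converges to a frame $\hat p_+$. For small $\delta>0$, the map $\mathrm{Fl}^\xi_{-\delta}\circ\iota_+\circ\mathrm{Fl}^\xi_\delta$ is now a diffeomorphism near $\hat p$ which extends $\iota_+$. In the same way $\iota_-$ extends, with $\hat p\mapsto\hat p_-$.

By continuity, the curvature function and all its derivatives along constant vector fields take the same values at $\hat p_-$, $\hat p$ and $\hat p_+$. Since $M_\pm$ are analytic, there is a local isomorphism $\chi$ of their Cartan geometries with $\chi(\hat p_-)=\hat p_+$. Over $\cI$ the maps $\iota_+$ and $\chi\circ\iota_-$ both preserve $\omega$, and they agree at $\hat p$. So they agree over $\cI$ near $\hat p$. The glued map preserves $\omega$ on both sides and is therefore smooth. Hence $\iota_+$ extends conformally near $p$.

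These extensions are unique, so they fit together on a neighbourhood of $\cI$. The resulting map preserves $V$, and hence also $-dt^2+h$, the metric for which $V$ has unit length. On the side $\rho<0$ it thus induces a local isometry from $N_-$ to $N_+$. Both spaces are complete, simply connected and analytic, so this extends to an isometry. We obtain a conformal local diffeomorphism $M\to M_+$ which commutes with the flows and is bijective off $\cI$. It covers a one-sheeted covering $Q\to Q_{N_+}$, so it is a diffeomorphism.
\end{proof}

\subsection{Twistor spinors on suspensions of Cheng--Yau domains}

A {\em bordered K\"ahler cone} is a manifold $Z^{2m+2}$ with non-empty boundary and a Ricci-flat K\"ahler structure $(\bk,J)$ of signature $(2,2m)$, smooth up to the boundary. We require a free and proper $\RR_+$-action whose generator satisfies $\nabla\zeta=\mathrm{id}$. The function $\Phi=-\bk(\zeta,\zeta)$ must be positive inside and vanish on the boundary. For $k\ge1$ the {\em suspension} of $Z$ is
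\[
M_k(Z)=\{(z,y)\in Z\times\RR^k:\ \Phi(z)=|y|^2\}/\RR_+ .
\]
It is a manifold without boundary of dimension $2m+k$, and $\bk+|dy|^2$ induces a Lorentzian conformal structure on it. The field $J\zeta$ induces a conformal Killing field which is lightlike on $y=0$ and timelike elsewhere.

For $k=1$ we also allow two different, possibly disconnected, cones $Z_\pm$ on the sides $\pm y\ge0$. They must have equivariantly identified collars on which the K\"ahler structures agree to infinite order along the boundary. A Riemannian counterpart of the suspension is the collapsing sphere product of \cite{Le10} and \cite{AL}.

\medskip\noindent{\bf Class (C).} {\em The universal covering of $M$ is a suspension with $m\ge2$ and $k\ge1$.}

\medskip
Let $B$ be a compact complex manifold of dimension $m\ge2$ with strictly pseudoconvex boundary. Suppose its interior carries a complete K\"ahler--Einstein metric of negative curvature, a {\em Cheng--Yau metric} (\cite{CY}). After scaling, it is given in holomorphic coordinates by $-(\log u)_{i\bar j}$, where
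\begin{equation}\label{MA}
\det\big(-(\log u)_{i\bar j}\big)=u^{-(m+1)} .
\end{equation}
We call the metric {\em smooth at infinity} if these functions $u$ are smooth up to the boundary and vanish there. For domains in $\CC^m$ this holds if and only if Fefferman's obstruction function vanishes on the boundary (\cite{LM}, \cite{Gr}).

\begin{prop}\label{CY}
Let $B$ carry a Cheng--Yau metric that is smooth at infinity, and let $Z$ be the canonical bundle of $B$ without its zero section. Then $Z$ is a bordered K\"ahler cone, and $M_k(Z)$ is a closed spin manifold with a twistor spinor. It is conformally flat only if the interior of $B$ is a ball quotient. For $k=1$ the Dirac current changes its causal type.
\end{prop}

\begin{proof}
We use Fefferman's ambient metric. Write the points of $Z$ locally as $\nu=w^{m+1}dz^1\wedge\dots\wedge dz^m$. The function $\Phi=|w|^2u$ is a constant multiple of $\|\nu\|^{2/(m+1)}$, so it is globally defined. Let $\bk$ have K\"ahler potential $-\Phi$, and let $\RR_+$ act by scaling $w$. By (\ref{MA}), the complex Hessian of $\Phi$ has determinant $(-1)^m|w|^{2m}$. Hence $\bk$ is non-degenerate up to the boundary. Also, the holomorphic volume form $d\nu$ has constant length and is therefore parallel.

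So the holonomy of $\bk+|dy|^2$ lies in $SU(1,m)$. This group lifts to a subgroup of $Spin_o(2,n)$ which fixes a spinor, and Proposition \ref{facts}(3) gives the twistor spinor. The tractor connection is flat only if $\bk$ is flat, that is, only if $B$ has constant holomorphic sectional curvature. For $k=1$ the endomorphism $\cA_\varphi$ commutes with $SU(1,m)$ on $\CC^{1,m}\oplus\RR$, so it is a multiple of $J$.
\end{proof}

\begin{example}[Calabi's ansatz, cf.\ \cite{EXX}]
Let $B$ be the unit disc bundle of a negative line bundle over an abelian variety of dimension $m-1$, with fibre norm $|z_0|^2e^{|z'|^2}$ in local coordinates $(z_0,z')$. Define $\xi\in[0,1]$ and $u$ by
\[
\log\big(|z_0|^2e^{|z'|^2}\big)=-\int_0^\xi\frac{(m+1)\,ds}{1-s^{m+1}}\,,\qquad
u=(m+1)\,\xi\,\Big(\frac{|z_0|^2}{1-\xi^{m+1}}\Big)^{\frac1{m+1}} .
\]
Then $u$ is analytic on $B$, vanishes simply on the boundary and solves (\ref{MA}). Since $B$ contains a complex torus, it is not a ball quotient. This gives examples for all $m\ge2$ and $k\ge1$.
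\end{example}

\section{Twistor spinors inducing timelike or twisting Dirac currents}

We start with the algebraic consequences of (\ref{cone}). Normal forms of $\cA_\varphi$ are also the basis of Leitner's local classification (\cite{Le07}). We write $(l\wedge e)x=\langle l,x\rangle e-\langle e,x\rangle l$.

\begin{lemma}\label{alg}
Let $A\neq0$ be a skew endomorphism of $\RR^{2,n}$, $n\ge3$, with $|Ax|^2\le0$ for all null $x$. Then there is $\kappa\ge0$ such that $B=A^2+\kappa$ satisfies $\langle Bx,x\rangle\ge0$ for all $x$. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $A^2=0$.
\item[(ii)] $A=l\wedge e$, where $l$ is null, $|e|^2=-1$ and $\langle l,e\rangle=0$.
\item[(iii)] There is a skew polynomial $J$ in $A$ which is a complex structure on a subspace $E$ of signature $(2,2m)$, $m\ge0$, and vanishes on $E^\perp$. For some $c>0$, the map $A-cJ$ is nilpotent on $E$. All null vectors of $\ker B$ lie in $E$, and $\kappa=c^2$ if $E^\perp=0$.
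\end{enumerate}
\end{lemma}

\begin{proof}
The form $q(x)=\langle A^2x,x\rangle$ is non-negative on null vectors. Let $|x|^2=1$ and $|y|^2=-1$. There are null vectors $x+ay$ and $x-by$ with $a,b>0$ and $ab=1$, and
\[
0\le b\,q(x+ay)+a\,q(x-by)=(a+b)\big(q(x)+q(y)\big).
\]
So there is $\kappa$ with $-q(x)\le\kappa\le q(y)$ for all such $x$ and $y$. This means $\langle B\,\cdot,\cdot\rangle\ge0$ (Finsler's lemma).

The map $B$ is symmetric for this semidefinite form, so modulo $\ker B$ it is diagonalizable with real eigenvalues. Hence $\RR^{2,n}$ is the orthogonal sum of the generalized kernel $E_0$ and of eigenspaces $E_\beta$, $\beta\ne0$. Each $E_\beta$ is definite, with the sign of $\beta$. All these spaces are $A$-invariant, and on $E_\beta$ we have $A^2=\beta-\kappa\le0$.

Suppose $\kappa<0$. Then no positive $\beta$ occurs. Also $E_0$ has neutral signature, being the sum of the totally null generalized eigenspaces of $A$ for $\pm\sqrt{-\kappa}$. This contradicts $n\ge3$, so $\kappa\ge0$.

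If some $\beta<0$ occurs, then $E=E_\beta$ has even dimension. It is thus a negative plane, and $\ker B$ is positive definite. If no $\beta<0$ occurs and $\kappa>0$, then $E=E_0$ has index 2. In both cases $E$ is a generalized eigenspace of $A^2$ for an eigenvalue $-c^2<0$. The semisimple part of $A/c$ on $E$ gives (iii).

In the remaining case $\kappa=0$ and $A$ is nilpotent. Then $|Ax|^2\le0$ for all $x$, so the image of $A$ has dimension at most 2. The rank is even, so the image is a negative semidefinite plane. It is degenerate because $A$ is nilpotent. This gives (i) or (ii).
\end{proof}

Since $\cA=\cA_\varphi$ is parallel, the lemma applies at all points with the same $\kappa$ and the same polynomial. Put $\cB=\cA^2+\kappa$. The function $g(V_\varphi,V_\varphi)=-\langle\cB X,X\rangle$ vanishes exactly where $\cB X=0$. If this happens on an open set, then differentiating twice with (\ref{conn}) gives $\cB=0$. Therefore
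\begin{equation}\label{dich}
\mbox{$V_\varphi$ is timelike on a dense open set,\quad or\quad $\cA_\varphi^2=-\kappa$.}
\end{equation}

The next proposition is the first global step. It uses the classical device of rescaling by the norm of the Weyl tensor (cf.\ \cite{FT}).

\begin{prop}\label{compact}
Let $M$ be closed and not conformally flat, and let $V$ be the vector field of a parallel skew endomorphism $\cA$. Suppose that $V$ is timelike on a dense set, or that $\cA^2$ is a negative constant. Then $n\ge4$, and the stabilizer $G$ of $V$ in $\Conf(M)$ is compact. The field $V$ is Killing for a metric in the conformal class and has no zeros.
\end{prop}

\begin{proof}
If $n=3$, we are in the first case. Where $V$ is timelike, the Cotton tensor is a trace-free tensor on the Euclidean plane $V^\perp$ which is skew in two arguments, so it vanishes. Hence $n\ge4$ and $W\not\equiv0$.

We construct a non-empty open set $U$, a metric $g_U$ of finite volume in the conformal class of $U$, and a timelike field $T$ on $U$, all invariant under $G$.

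In the first case let $U$ be the set where $V$ is timelike and $W\ne0$. As $V$ inserts trivially into $W$, we have $|W|^2_g>0$ on $U$. Take $g_U=|W|_g\,g$ and $T=V$.

In the second case we may assume $\cA^2=-1$. Then $V$ is lightlike and nowhere zero. Let $\Lambda\subset T^*M$ be the annihilator of $V$. It contains $V^\flat$, the quotient $\Lambda/\RR V^\flat$ is Euclidean, and $W$ is a section of $\Lambda^{\otimes4}$. Filter $\Lambda^{\otimes4}$ by the number of factors $V^\flat$. Let $j$ be maximal such that $W$ lies everywhere in the $j$-th step. The class of $W$ in the $j$-th quotient is a sum of terms $(V^\flat)^{\otimes j}\otimes w$, in various orderings, with $w\in(\Lambda/\RR V^\flat)^{\otimes(4-j)}$. The sum of the $|w|^2$ is a smooth function $f\ge0$ on $M$, and $f\not\equiv0$. Under $g\mapsto e^{2\omega}g$ it is multiplied by $e^{-(4+2j)\omega}$. So we take $U=\{f>0\}$ and $g_U=f^{1/(2+j)}g$.

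The field $V$ is Killing for $g_U$. For this metric, $\cA V=-X$ and (\ref{kill}) give $g_U(\sP V,V)=1$. Hence $T=\sP V-\frac12(1+|\sP V|^2)V$ is invariant and timelike.

In both cases $g_U$ and $T$ reduce $\cG|_U$ invariantly to a compact structure group. Let $C\subset U$ be a compact ball. By Proposition \ref{facts}(4), the set $G_C=\{\gamma\in G:\gamma C\cap C\ne\emptyset\}$ is compact. Since $U$ has finite volume, there is a finite maximal family of disjoint translates $\gamma_iC$. Then $G=\bigcup_i\gamma_iG_C$ is compact.

Averaging over $G$ gives a metric for which $V$ is Killing. At a zero of $V$ the skew map $\nabla^gV$ would have only causal or zero vectors in its image. Its rank would be even and at most one, so it would vanish. This would force $V\equiv0$.
\end{proof}

\begin{prop}\label{nil}
Let $M$ be closed and not conformally flat, and let $\varphi$ be a twistor spinor with $\cA=\cA_\varphi$ of type (ii). If $V=V_\varphi$ is timelike everywhere, then $M$ is of class (R). Otherwise it is of class (A).
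\end{prop}

\begin{proof}
Since $\cA^2=l\otimes l$, the tractor $l$ is parallel and determined up to sign. For given $l$, the tractor $e$ is determined modulo $l$. So the pairs $\pm(l,e)$ form an affine line bundle over $M$. By (\ref{dich}) and Proposition \ref{compact}, we can average a section to make it invariant under the flow of $V$. Nothing below depends on the sign.

We have $\nabla e=\tau\otimes l$ for a smooth 1-form $\tau$ on $M$. Put $\sigma=\langle l,X\rangle$ and $f=\langle e,X\rangle$. Then $\cA X=\sigma e-fl$, and (\ref{conn}) gives
\begin{equation}\label{tau}
g(V,V)=-\sigma^2,\qquad V^\flat=\sigma\,df-f\,d\sigma-\sigma^2\tau .
\end{equation}
Let $\cI=\{\sigma=0\}$. Off $\cI$ use the metric $\hat g=\sigma^{-2}g$, for which $V$ is a unit Killing field. For this metric $l=\pm Y$, so $\sP=0$. Also $\cA(TM)\subset\RR Y$, so $V$ is parallel by (\ref{kill}). On a Ricci-flat manifold $D\varphi$ is parallel (cf.\ \cite{BFGK}). Hence on each component of $M\setminus\cI$, either $D\varphi$ or $\varphi$ is a non-trivial parallel spinor.

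Put $\alpha=-\hat g(V,\cdot)$ and $h=\hat g+\alpha^2$. The Riemannian metric $\alpha^2+h$ has the same Levi-Civita connection as $\hat g$. If $\cI=\emptyset$, it is a Ricci-flat metric on a closed manifold. By the theorems of Cheeger--Gromoll (\cite{ChG}), Bochner and Bieberbach, a finite covering is the product of a flat torus and a closed simply connected manifold. The field $V$ is tangent to the torus, so $M$ is of class (R).

Now let $\cI\ne\emptyset$. On $\cI$ we have $\cA X=-fl$, and $V$ has no zeros. Hence $f\ne0$ and $l\notin\RR X$ there, and the latter means $d\sigma\ne0$. So $\rho=\sigma/f$ is an invariant defining function near $\cI$. By (\ref{tau}),
\[
\tau=\alpha+d(f/\sigma)\qquad\mbox{on }M\setminus\cI .
\]
By continuity, $\tau$ is closed and $\tau(V)=1$ on all of $M$. Let $\hat M$ be the smallest covering on which $\tau=du$ is exact. The flow of $V$ identifies $\hat M$ with $\RR\times Q$, where $Q=\{u=0\}$ is connected. The preimage of $\cI$ is $\RR\times L$ for a hypersurface $L\subset Q$. With $t=u-f/\sigma$ we have $\hat g=-dt^2+h$, and $h$ is a Ricci-flat metric on $Q\setminus L$. Near $\cI$ the metric $\rho^2\hat g=f^{-2}g$ is smooth and Lorentzian. By (\ref{scri}), this says that $h$ has the form (\ref{sc}).

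It remains to determine the global shape of $Q$. The function $|f/\sigma|$ is proper on $M\setminus\cI$. By (\ref{sc}) and the compactness of $\cI$, its gradient for $\alpha^2+h$ is bounded. So this metric is complete, and hence $h$ is complete. Likewise $\tau^2+\gamma$ is a Riemannian metric on the compact manifold $\cI$, so $(L,\gamma)$ is complete.

The rescalings of $h$ near $L$ converge locally smoothly to the cone over $(L,\gamma)$. This cone is therefore Ricci-flat, and $\Ric_L=(n-3)\gamma$. Since $n\ge4$, Myers' theorem shows that the components of $L$ are compact.

Each side of a component of $L$ is thus a conical end of some component $N$ of $Q\setminus L$, and every $N$ has such an end. If $N$ had a second end, then by the splitting theorem it would be the product of a line and a compact manifold. Its volume growth would be linear, which excludes a conical end. So every $N$ has exactly one end. As $Q$ is connected, $L$ is connected and $Q=N_+\cup L\cup N_-$ is compact. Thus $(Q,h,\rho)$ is a Ricci-flat pair and $\hat M=\cM(Q)$.

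The deck group is the period group of $\tau$. It acts by translations of $u$ combined with automorphisms of the pair. The action is proper and $Q$ is compact, so the group is $\ell\ZZ$. Finally, the parallel spinors on $\RR\times N_\pm$ restrict to parallel spinors on $N_\pm$.
\end{proof}

In case (iii) we have a parallel splitting $\cT=E\oplus F$, where $F=E^\perp$ is Euclidean of rank $k=n-2m$. We put $\Sigma=\{p\in M:X_p\in E\}$.

\begin{prop}\label{cx}
Let $M$ be closed and not conformally flat, and let $\varphi$ be a twistor spinor with $\cA_\varphi$ of type (iii). If $k=0$, then $M$ is of class (F). If $k\ge1$, then $M$ is of class (S) if $\Sigma=\emptyset$ and of class (C) otherwise.
\end{prop}

\begin{proof}
Let $V$ be the vector field of $J$. If $k=0$, then $J$ is a parallel orthogonal complex structure on $\cT$. This characterizes Fefferman spaces locally, with $V$ tangent to the fibres (\cite{CG10}). Proposition \ref{compact} now gives class (F).

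Let $k\ge1$. Write $X=X_E+X_F$ and $s=|X_F|$, so that $g(V,V)=-s^2$. Along $\Sigma$ we have $F\perp X$, so $\nabla X_F:TM\to F$ is onto. Hence $\Sigma$ is a compact submanifold of codimension $k$ with spacelike normal bundle $F$.

\smallskip
{\em Step 1: the geometry off $\Sigma$} (for the local part cf.\ \cite{Le07}, \cite{AL}). Use the metric $g_1=s^{-2}g$, for which $|X_F|^2=1$ and $|X_E|^2=-1$. Differentiating gives $TM=D_E\oplus D_F$, where $D_E=E\cap X_E^\perp$ and $D_F=F\cap X_F^\perp$. It follows that $Y=\frac12(X_F-X_E)$.

By (\ref{conn}), both distributions are parallel for $g_1$, and $\sP$ equals $-\frac12$ on $D_E$ and $\frac12$ on $D_F$. So $g_1$ is locally a product $S\times K$, with $\Ric_S=-2m\,g_S$ and $\Ric_K=(k-2)g_K$. The same formulas identify $E$ and $F$, with their connections, with the pulled-back tangent bundles of the Ricci-flat cones
\[
-dr^2+r^2g_S\qquad\mbox{and}\qquad dr^2+r^2g_K .
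\]
Thus $J$ makes the first cone K\"ahler, and $S$ is Einstein--Sasaki with Reeb field $V$.

The Riemannian metric $g_+=g_1+2\,g_1(V,\cdot)^2$ is also a local product, and
\[
|d\log s|^2_{g_+}=g^{-1}(ds,ds)+2(V\log s)^2 .
\]
The first term is bounded because $s$ is the norm of a smooth section of a Euclidean bundle. The second is bounded because $V\log s=\frac1n\mathrm{div}_gV$. So $g_+$ is complete. By de Rham's theorem, the universal covering of each component of $M\setminus\Sigma$ is a global product $S\times K$.

Along a slice $\{p\}\times K$ the bundle $E$ has a parallel frame. The parallel spinor of $\cT=E\oplus F$ therefore yields a parallel spinor on the cone over $K$. If $\Sigma=\emptyset$, then $M$ is of class (S). From now on let $\Sigma\ne\emptyset$.

\smallskip
{\em Step 2: $F$ is flat.} This is clear for $k\le2$. For $k\ge3$ the factor $K$ is compact by Myers' theorem. Let $\Omega^F$ be the curvature of $F$. On $S\times K$ the function
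\[
|\Omega^F|^2_{g_1}=s^4\,|\Omega^F|^2_g
\]
depends only on the point of $K$, where it is the squared norm of the curvature of the cone. There are points $(p_i,q_i)$ with $s\to0$. Since $\log s$ has bounded gradient, $s(p_i,q)\to0$ for every $q\in K$. But $|\Omega^F|_g^2$ is bounded on $M$, so $\Omega^F=0$. In particular $m\ge2$. Otherwise $S$ would have constant curvature, and $\cT$ would be flat.

Pass to the universal covering $\tilde M$, over which $F=\RR^k$ is trivial. Let $\cQ$ be the bundle of positive vectors in the null line bundle, with its tautological tensor $\mathbf g=\langle\nabla X,\nabla X\rangle$. Put $y=X_F:\cQ\to\RR^k$ and $r=|y|$. Off $\Sigma$, the map $y/r$ is constant along $D_E$ and maps $K$ locally isometrically to the unit sphere. Hence
\begin{equation}\label{split}
\mathbf g=r^2g_1=(-dr^2+r^2g_S)+|dy|^2 .
\end{equation}

{\em Step 3: the cones.} Fix a unit vector $e_1\in\RR^k$. The set $M'=\{y\in\RR e_1\}$ is a Lorentzian submanifold of $\tilde M$ of dimension $2m+1$, and for $k=1$ it is all of $\tilde M$. It contains $\Sigma$ as a hypersurface, and $M'\setminus\Sigma$ is a union of leaves of $D_E$. So $g_S$ is an Einstein metric with smooth conformal boundary $\Sigma$ on both sides.

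After choosing a metric on $\Sigma$, it has a unique normal form $g_S=x^{-2}(dx^2+g_x)$ near $\Sigma$. Here $g_x$ is smooth across $x=0$, and $x$ has the sign of $\langle y,e_1\rangle$. As $\dim\Sigma=2m$ is even, all odd derivatives of $g_x$ vanish at $x=0$ (cf.\ \cite[Chapter 4]{FG}). Indeed, the Einstein equation expresses
\[
(\nu-2m)\,\partial_x^\nu g-\mathrm{tr}(\partial_x^\nu g)\,g
\]
at $x=0$ by lower derivatives. For odd $\nu$ these terms vanish inductively by parity, and the operator on $\partial_x^\nu g$ is invertible.

On each side, $g_x$ is therefore a smooth function of $\varrho=x^2\ge0$. With $r=|x|\,a$ we get
\[
\bk:=-dr^2+r^2g_S=-\varrho\,da^2-a\,da\,d\varrho+a^2g_x .
\]
This is smooth and non-degenerate up to $\varrho=0$, and the parallel tensor $J$ extends smoothly as well. With $\varrho$ as the boundary coordinate, the two halves of $\cQ|_{M'}$ are thus bordered K\"ahler cones $Z_\pm$ with $\Phi=r^2$.

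Their metrics agree to infinite order along the boundary. So do their complex structures. For $J=\nabla(J\zeta)$ is parallel and skew, and $J\zeta$ is the lift of $V$, which is the same along both boundaries. For $k=1$ we have $y=xa$, and (\ref{split}) shows that $\tilde M$ is the suspension of $Z_\pm$.

\smallskip
{\em Step 4: $k\ge2$.} The elements of $\mathfrak{so}(k)$, extended by zero on $E$, are parallel skew endomorphisms over $\tilde M$. Their vector fields span $D_F$ and vanish on $\Sigma$. They are bounded for a Riemannian metric lifted from $M$, hence complete. So they generate an action of the universal covering group of $SO(k)$.

By Proposition \ref{facts}(1), $y$ is equivariant, and at a point $p\in\Sigma$ the group acts on $\cT_p$ through $SO(k)$. By Proposition \ref{facts}(4), the action itself factors through $SO(k)$. The stabilizer of $e_1$ fixes $M'$ pointwise, so every orbit in $\cQ$ meets $Z=Z_+$ exactly once. Let $\pi:\cQ\to Z$ be the resulting projection. Then $(\pi,y)$ is a bijection from $\cQ$ onto $\{\Phi=|y|^2\}$.

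A rotation sending $e_1$ to $-e_1$ acts on $M'$ as $x\mapsto-x$, by uniqueness of the normal form. So the coordinates of $Z$ near its boundary are even smooth functions on $\cQ|_{M'}$. Near $\Sigma$ we can use an invariant retraction together with $y$ as coordinates. In these, an even smooth function on the slice is a smooth function of $|y|^2$ and of the base point, by Whitney's theorem. Hence $\pi$ is smooth.

By (\ref{split}) and continuity, $(\pi,y)$ pulls $\bk+|dy|^2$ back to $\mathbf g$. The kernel of $\mathbf g$ is spanned by the generator of $\RR_+$, which is not mapped to zero. So $(\pi,y)$ is an immersion, and it induces a conformal diffeomorphism $\tilde M\to M_k(Z)$.
\end{proof}

\section{Twistor spinors on closed manifolds}

We can now answer both questions of the introduction.

\begin{theorem}\label{main}
Let $(M^n,g)$, $n\ge3$, be a closed Lorentzian spin manifold with a twistor spinor $\varphi$. If $M$ is not conformally flat, it belongs to one of the following classes.

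\medskip
\begin{tabular}{ll}
(B) & $\bullet$ locally conformally Brinkmann, away from the zeros of a twistor spinor\\
(F) & $\bullet$ locally Fefferman, with a relatively compact fibre flow\\
(R) & $\bullet$ finite quotient of a flat torus times a closed space with parallel spinor\\
(S) & $\bullet$ quotient of an Einstein--Sasaki space times a space with Killing spinor\\
(A) & $\bullet$ mapping torus of a Ricci-flat pair with parallel spinors\\
(C) & $\bullet$ quotient of a suspension of bordered K\"ahler cones
\end{tabular}

\medskip\noindent Furthermore, in this situation:
\begin{enumerate}
\item Either $V_\varphi$ is lightlike and non-twisting wherever it is non-zero, or $\varphi$ has no zeros and $V_\varphi$ is Killing for a metric in the conformal class.
\item If $V_\varphi$ is timelike at some but not at all points, then $M$ is of class (A) or (C).
\end{enumerate}
Every class contains closed manifolds with twistor spinors which are not conformally flat. The situation in 2.\ occurs in both (A) and (C).
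\end{theorem}

\begin{proof}
We apply Lemma \ref{alg} to $\cA=\cA_\varphi$. In case (i) the image of $\cA$ is totally null, so $V=V_\varphi$ is lightlike where it is non-zero. Near such a point choose a metric for which $V$ is Killing. For $v\perp V$, formula (\ref{kill}) shows that $\nabla^g_vV$ is null. It is also orthogonal to $V$, so it is a multiple of $V$. Hence $dV^\flat$ vanishes on $V^\perp$, and $M$ is of class (B).

The cases (ii) and (iii) are covered by Propositions \ref{nil} and \ref{cx}. In these cases (\ref{dich}) and Proposition \ref{compact} give assertion 1.

For assertion 2 we have $\cB\ne0$ and $\cB X_p=0$ at some point $p$. In case (ii), $M$ is of class (A) by Proposition \ref{nil}. In case (iii) we have $p\in\Sigma$, so $M$ is of class (C) unless $k=0$.

Suppose $k=0$. Then $\mathcal N=\cA-cJ$ is parallel and nilpotent, and $\cB=(2cJ+\mathcal N)\mathcal N$. So $\mathcal N\neq0$ and $\mathcal NX_p=0$. The flow of the vector field of $\mathcal N$ fixes $p$ and acts on $\cT_p$ by $\exp(\pm t\mathcal N)$, which is unbounded. But $\mathcal N$ commutes with $J$, so this flow lies in the stabilizer of the vector field of $J$. That group is compact by Proposition \ref{compact}, a contradiction.

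The examples were given in section 3.
\end{proof}

In low dimensions we obtain the following global version of the list in \cite[Theorem 5.1]{BL}. By a gravitational instanton we mean a non-flat hyperk\"ahler ALE 4-manifold.

\begin{cor}\label{low}
A closed Lorentzian manifold of dimension $n\le5$ which carries a twistor spinor and is not conformally flat is of one of the following kinds.

\medskip
\begin{tabular}{ll}
$n=3:$ & $\bullet$ class (B)\\[1mm]
$n=4:$ & $\bullet$ class (B) or class (F)\\[1mm]
$n=5:$ & $\bullet$ class (B)\\
& $\bullet$ finitely covered by $\Sp^1\times K3$ with a Ricci-flat product metric\\
& $\bullet$ conformal to a Lorentzian Einstein--Sasaki manifold\\
& $\bullet$ $\cM(Q_N)/\ZZ$, where $N$ is a gravitational instanton\\
& $\bullet$ class (C) with $m=2$ and $k=1$
\end{tabular}

\medskip\noindent Every gravitational instanton $N$ occurs. The corresponding manifolds fibre over the circle with fibre $\#_p(\Sp^2\times\Sp^2)$, where $p=b_2(N)$.
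\end{cor}

\begin{proof}
Einstein manifolds of dimension at most 3 have constant curvature. So do 4-manifolds whose cone has a parallel spinor (cf.\ \cite{BFGK}). Hence for $n\le5$ the classes (R), (S), (A) and (C) are conformally flat, except in the cases listed for $n=5$.

In class (A) with $n=5$, the link $L$ is a spherical space form. So the halves are hyperk\"ahler ALE spaces. By \cite{Kr} they are diffeomorphic to minimal resolutions of $\CC^2/\Gamma$, and in particular simply connected. Now Propositions \ref{rigid} and \ref{double} apply.

The two halves of $Q_N$ are glued by $\theta\mapsto-\theta$, which is isotopic to the identity of $\Sp^3/\Gamma$. So $Q_N$ is the ordinary double of a plumbing of $p$ disc bundles over $\Sp^2$ with even Euler numbers. This double is $\#_p(\Sp^2\times\Sp^2)$ (\cite[section 5.1]{GS}).
\end{proof}

Finally, Proposition \ref{compact} extends to the whole conformal group.

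\begin{cor}
Let $M$ be as in Theorem \ref{main}, not conformally flat and not of class (B). Then $\Conf(M)$ is compact.
\end{cor}

\begin{proof}
By Corollary \ref{low} we have $n\ge4$. Let $G$ be the subgroup of finite index which preserves the orientations and the spin structure. A double covering of $G$ acts linearly on the finite-dimensional space of twistor spinors.

Suppose that $\varphi_j=\gamma_j\varphi$ is unbounded, and let $\varphi_j/\|\varphi_j\|\to\psi$ along a subsequence with $\|\varphi_j\|\to\infty$. All $\cA_{\varphi_j}$ have the same eigenvalues, so $\cA_\psi$ is nilpotent. It is of type (ii), since $M$ is not of class (B). The integral
\[
I(V)=\int_Mg(V,V)\,\big|\,|W|^2_g\,\big|^{(n+2)/4}\,d\mathrm{vol}_g
\]
is conformally invariant. So $I(V_{\varphi_j})$ is constant, and $I(V_\psi)=0$. But $V_\psi$ is timelike on a dense set, on which $|W|_g^2>0$ wherever $W\ne0$. This is a contradiction.

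Hence the action is bounded and preserves a Hermitian product. For an orthonormal basis $(\varphi_i)$, the field $V=\sum V_{\varphi_i}$ is $G$-invariant. If it is not timelike on a dense set, then all $V_{\varphi_i}$ are lightlike and pointwise proportional on some open set. Being conformal Killing fields, they are then constant multiples of $V_{\varphi_1}$, and $\cA_{\varphi_1}^2$ is a negative constant by (\ref{dich}). In either case Proposition \ref{compact} applies to $V$.
\end{proof}

Class (B) has to be excluded here. The product of the flat torus $\RR^{1,2}/\ZZ^3$ with a Ricci-flat $K3$ surface has a non-compact isometry group.

\end{document}
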